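\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}

\title[Characterizing relatively hyperbolic groups]{Characterizing relatively hyperbolic groups\\ by their asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group. By work of Gromov, $G$ is hyperbolic exactly when its asymptotic cones are real trees, and virtually nilpotent exactly when they are proper. We prove a theorem that joins these two: $G$ is hyperbolic relative to virtually nilpotent subgroups if and only if the pieces of its asymptotic cones (their maximal subsets without cut points) are simply connected and uniformly doubling. The peripheral subgroups are not given in advance: they are produced from the geometry of the cones.

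We also characterize hyperbolicity relative to wide subgroups by a linear bound on detours in the pieces. It follows that both classes of groups are closed under sublinear bi-Lipschitz equivalence.
\end{abstract}

\maketitle

\section{Definitions and statements}

Let $(X,d)$ be a geodesic space. Given a non-principal ultrafilter $\omega$, basepoints $o_n\in X$ and scaling factors $d_n\to\infty$, the ultralimit of the pointed spaces $(X,d/d_n,o_n)$ is a complete geodesic space, called an \emph{asymptotic cone} of $X$. When we speak of the cones of $X$, all choices of these data are allowed. The cones of a finitely generated group are those of a fixed Cayley graph. Limits are taken along $\omega$, and \emph{almost surely} means for a set of indices belonging to $\omega$.

We will often pass between paths in $X$ and paths in a cone. Paths of length $O(d_n)$ at distance $O(d_n)$ from $o_n$ converge to a Lipschitz path. Conversely, let $c$ be a rectifiable path from $\lim x_n$ to $\lim y_n$. By subdividing $c$ and joining representatives of the subdivision points by geodesics, we get paths $c_n$ from $x_n$ to $y_n$ such that $\lim {\rm length}(c_n)/d_n\leq{\rm length}(c)$ and $\lim c_n$ is as close to $c$ as we wish. We call this \emph{lifting} $c$.

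\subsection{Pieces and relative hyperbolicity}

\begin{defn}
A \emph{piece} of a complete geodesic space is a maximal subset among those which are path-connected, have more than one point, and remain path-connected when any one point is removed.
\end{defn}

We use the following facts from \cite[Section 2]{DS}. A piece is closed and contains every geodesic joining two of its points. Distinct pieces share at most one point, and every simple closed curve lies in a piece. The nearest point projection $\pi_P$ onto a piece $P$ is well defined and $1$-Lipschitz, and
\begin{equation}\label{gate:eq}
\text{if }\pi_P(x)\neq\pi_P(y),\text{ every path from $x$ to $y$ contains }\pi_P(x)\text{ and }\pi_P(y).
\end{equation}
There are no pieces exactly when the space is a real tree.

The space $X$ is \emph{asymptotically tree-graded} with respect to a family $\{A_\alpha\}$ of subsets if the following holds in every cone. The non-empty sets $\lim A_{\alpha_n}$ are geodesic, two of them share at most one point unless their indices agree almost surely, and every simple closed curve lies in one of them.

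By a theorem of Dru\c tu, Osin and Sapir \cite{DS}, a finitely generated group $G$ is \emph{hyperbolic relative to} the subgroups $H_1,\dots,H_r$ if and only if it is asymptotically tree-graded with respect to their left cosets. In that case each $H_i$ is finitely generated and undistorted \cite{DS,Osi}. We allow $r=0$, which means that $G$ is hyperbolic, and we allow $r=1$ with $H_1=G$.

\subsection{The main results}

A metric space is \emph{$D$-doubling} if each of its balls is covered by $D$ balls of half the radius. Our main result is the following.

\begin{teo}\label{main:teo}
A finitely generated group $G$ is hyperbolic relative to virtually nilpotent subgroups if and only if there is a constant $D$ such that every piece of every asymptotic cone of $G$ is simply connected and $D$-doubling.
\end{teo}

The two extreme cases are classical. A geodesic space is hyperbolic if and only if its cones have no pieces. This is due to Gromov \cite{Gro93}, and Frigerio and Sisto \cite{FS} derive it from a linear bound on the thickness of triangles. At the other end, a finitely generated group is virtually nilpotent if and only if all its cones are proper. This is a form of Gromov's theorem on polynomial growth \cite{Gro81,Dru02}, and it is used in our proof.

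The criteria for relative hyperbolicity in \cite{DS}, \cite{Dru09} and \cite{CHK} start from a family of subgroups or subsets of $G$, and test whether it is a peripheral structure. Theorem~\ref{main:teo} refers only to the cones as metric spaces. Cut points alone do not suffice for such a statement. Most mapping class groups have cut points in all their cones and are not hyperbolic relative to proper subgroups \cite{Beh,BDM}; see the discussion in \cite[Section 6.3]{DruQI}.

The closest earlier result we know is due to Hruska and Kleiner \cite{HK}. They prove that a CAT(0) group with isolated flats is hyperbolic relative to virtually abelian subgroups, and in particular that the maximal flats are periodic. There the flats are present in the space and isolated by assumption. Here the pieces are not assumed to be limits of a fixed family of subsets, nor to be homogeneous, unbounded, or manifolds. All of this is part of the conclusion.

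Cones of groups with at most quadratic Dehn function are simply connected \cite{Pap}, and pieces are retracts. Hence we have:

\begin{cor}\label{quad:cor}
Let $G$ have at most quadratic Dehn function, and suppose that the pieces of its cones are uniformly doubling. Then $G$ is hyperbolic relative to virtually nilpotent subgroups. In particular, $G$ is hyperbolic or contains $\Z^2$.
\end{cor}

\subsection{Detours}

Bonk \cite{Bon} showed that a geodesic space is hyperbolic exactly when detours around large balls centred on geodesics have superlinear length; see also \cite{FS}. Our second result says that relative hyperbolicity follows if, in the cones, detours are uniformly short wherever they exist.

\begin{defn}
A geodesic space $P$ is \emph{$C$-wide} if it is unbounded and, for all $x,y,p\in P$, there is a path from $x$ to $y$ of length at most $C\,d(x,y)$ whose distance from $p$ is at least $d(p,\{x,y\})/C$.
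\end{defn}

\begin{teo}\label{space:teo}
Let $X$ be a geodesic space, and suppose that for some $C$ every piece of every asymptotic cone of $X$ is $C$-wide. Then $X$ is asymptotically tree-graded with respect to a family $\calA$ of subsets. In each cone, the non-empty limits of elements of $\calA$ are precisely the pieces.
\end{teo}

An infinite finitely generated group is \emph{wide} if none of its cones has a cut point.

\begin{teo}\label{wide:teo}
A finitely generated group $G$ is hyperbolic relative to wide subgroups if and only if there is a constant $C$ such that every piece of every asymptotic cone of $G$ is $C$-wide.
\end{teo}

A sublinear bi-Lipschitz equivalence between groups, in the sense of Cornulier \cite{Cor}, induces uniformly bi-Lipschitz homeomorphisms between their cones. So Theorems~\ref{main:teo} and~\ref{wide:teo} give at once:

\begin{cor}\label{sbe:cor}
Let $G'$ be hyperbolic relative to wide (respectively, virtually nilpotent) subgroups. Suppose that, for some $\lambda$, every cone of $G$ is $\lambda$-bi-Lipschitz homeomorphic to a cone of $G'$. Then $G$ is hyperbolic relative to wide (respectively, virtually nilpotent) subgroups. This applies whenever $G$ and $G'$ are sublinearly bi-Lipschitz equivalent.
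\end{cor}

For quasi-isometric groups this follows from Dru\c tu's work \cite{Dru09}. A quasi-isometry carries the peripheral cosets of $G'$ to subsets of $G$, whereas Corollary~\ref{sbe:cor} requires no map between the groups.

\subsection{Plan of the proof}

In Section~\ref{main:sec} we show that, under the hypothesis of Theorem~\ref{main:teo}, the stabilizer of each piece has dense orbits in it. This is a counting argument, in the spirit of the Morse--Hedlund theorem that low complexity forces periodicity \cite{MH}. Theorems~\ref{space:teo} and~\ref{wide:teo} are proved in Section~\ref{wide:sec}. In Section~\ref{nil:sec} we use the structure of approximate groups to identify the pieces with nilpotent Lie groups, and conclude.

\section{The counting argument}\label{main:sec}

We start with an observation valid in any complete geodesic space. Suppose that a path from $x$ to $y$ avoids a point $p$ of a geodesic $[x,y]$. Then it contains an arc which meets $[x,y]$ only at its endpoints $x',y'$, one on each side of $p$. Together with $[x',y']$ this arc forms a simple closed curve, so $[x',y']$ lies in a piece.

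\begin{lemma}\label{piece:lemma}
Let $x,y$ be points of a complete geodesic space with $d(x,y)>2t$.
\begin{enumerate}
\item At most one piece passes within distance $t$ of both $x$ and $y$.
\item Such a piece exists if every point at distance more than $t$ from $\{x,y\}$ is avoided by some path from $x$ to $y$.
\item If $P\neq P'$ are pieces, some point lies on every path from $P$ to $P'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the set of points of a geodesic $[x,y]$ at distance more than $t$ from its endpoints. By \eqref{gate:eq}, a piece as in (1) contains $I$, so it is unique. In (2), the observation above shows that each point of $I$ has a neighbourhood in $I$ contained in a piece. Since $I$ is connected, it lies in one piece, and so does its closure. In (3), the map $\pi_P$ is constant on $P'$, since otherwise a geodesic in $P'$ would contain two points of $P$. By \eqref{gate:eq}, its value is the required point.
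\end{proof}

For the rest of this section $X$ is a Cayley graph of $G$, and all pieces of its cones are simply connected and $D$-doubling. In particular they are proper. Up to translation and rescaling, every cone is based at the identity and has scaling factors $d_n=2^{k_n}$, with integers $k_n\to\infty$.

The group $\calG$ of sequences $(g_n)$ in $G$ with $\lim d(1,g_n)/d_n<\infty$ acts on the cone by isometries. Let $\calG_P$ be the stabilizer of a piece $P$. We call $P$ \emph{homogeneous} if one, equivalently every, orbit of $\calG_P$ in $P$ is dense. Our goal is the following.

\begin{prop}\label{hom:prop}
Every piece of every cone of $G$ is homogeneous.
\end{prop}

The idea is this. A non-homogeneous piece contains many short segments which are inequivalent under its stabilizer. The phenomenon repeats at smaller and smaller scales of $X$, and so produces many different views from the identity. But the doubling condition bounds the number of ways in which a view can be extended to a larger scale, however large the ratio of the two scales is.

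Simple connectivity enters this section only through the next lemma.

\begin{lemma}\label{detour:lemma}
There is $K=K(D)$ with the following property. Let $p$ lie on a geodesic $[x,y]$ in a cone, and suppose that some path from $x$ to $y$ avoids the closed ball of radius $s>0$ about $p$. Then the two points of $[x,y]$ at distance $s$ from $p$ are joined by a path of length at most $Ks$ whose distance from $p$ is at least $7s/8$.
\end{lemma}

\begin{proof}
Call the two points $a,b$. The observation above gives a simple closed curve which meets the sphere of radius $s$ about $p$ exactly in $a$ and $b$. One of its two arcs from $a$ to $b$ runs inside the sphere, and the other outside. The curve lies in a piece $P$, so it bounds a singular disc $u\colon D^2\to P$.

The closed set $\{z:\,d(p,u(z))=s\}$ separates, in $D^2$, a point of the first arc from a point of the second. Hence one of its components does, and this component must contain the two boundary points corresponding to $a$ and $b$. So $a$ and $b$ lie in a connected subset $S$ of $P$ contained in the sphere.

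Take a maximal $s/8$-separated subset of $S$ containing $a$ and $b$. Its cardinality is bounded in terms of $D$. Since $S$ is connected, this subset contains a sequence of distinct points from $a$ to $b$ with steps at most $s/4$. Join consecutive points by geodesics.
\end{proof}

Segments will be oriented and parametrized by arc length. Two segments of the same length $\ell$ are \emph{$\eta$-close} if their initial points, and also their final points, are at distance at most $\eta\ell$. Lemma~\ref{piece:lemma}(1) gives:
\begin{equation}\label{close:eq}
\text{if }\sigma\subseteq P\text{ and }\sigma'\subseteq P'\text{ are $\tfrac15$-close, then the pieces $P,P'$ coincide.}
\end{equation}
By the doubling condition we can fix $N=N(D)$ with the following property: among any $N$ segments of length $1$ lying in one piece and in one ball of radius $3$, two are $\frac1{20}$-close.

\begin{defn}
A \emph{rod of level $k$} is a geodesic edge path $\sigma$ in $X$ of length $2^k$ with the following property. It is the central part of a geodesic of length $2^{k+2}$, whose endpoints are joined by a path of length at most $3K2^k$ at distance at least $2^k$ from the midpoint of $\sigma$.

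The \emph{marks} of $\sigma$ are the points $x_i=\sigma(i2^k/N)$, for $0\leq i<N$. The rod is \emph{rigid} if there are no $g\in G$ and $i\neq j$ such that $g\sigma$ is $\frac1{10}$-close to $\sigma$ and $d(gx_i,x_j)\leq 2^k/(2N)$.

A rod $\tau$ is \emph{$J$-linked} to a rod $\sigma$ of level $k$ if, for every $p\in X$, some endpoint of $\tau$ is joined to some endpoint of $\sigma$ by a path of length at most $J2^k$ at distance at least $2^k/J$ from $p$.
\end{defn}

All these notions are invariant under left translation.

\begin{lemma}\label{rod:lemma}
Fix $m\geq0$. In a cone with scaling factors $2^{k_n}$, let the segments $\sigma,\tau$ be limits of rods $\sigma_n,\tau_n$ of levels $k_n$ and $k_n-m$.
\begin{enumerate}
\item Each of $\sigma,\tau$ lies in a piece.
\item They lie in the same piece if and only if, for some $J$, almost surely $\tau_n$ is $J$-linked to $\sigma_n$.
\item If the rods $\sigma_n$ are rigid, the piece containing $\sigma$ is not homogeneous.
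\end{enumerate}
\end{lemma}

\begin{proof}
(1) Pass to the limit in the definition of a rod, and apply the observation at the start of the section.

(2) If the rods are $J$-linked, every point of the cone is avoided by a path from $\tau$ to $\sigma$. So the pieces coincide by Lemma~\ref{piece:lemma}(3).

Conversely, let $\sigma,\tau$ lie in one piece, and let $c$ be a geodesic from $\tau(0)$ to $\sigma(0)$. For each $q\in c$ there is a piecewise geodesic path from an endpoint of $\tau$ to an endpoint of $\sigma$ which avoids $q$, and hence avoids a ball about $q$. By compactness of $c$, there are finitely many paths between endpoints, $c$ among them, and an $\varepsilon>0$, such that every point of the cone is at distance at least $\varepsilon$ from one of these paths. Lifting them gives the required $J$.

(3) Suppose that the piece $P\supseteq\sigma$ is homogeneous, and let $x_0,\dots,x_{N-1}$ be the limits of the marks. Choose $g_i\in\calG_P$ with $d(g_ix_i,x_0)<1/(5N)$. The $N$ segments $g_i\sigma$ lie in $P\cap B(x_0,2)$, so $g_i\sigma$ and $g_j\sigma$ are $\frac1{20}$-close for some $i\neq j$. Set $g=g_j^{-1}g_i$. Then $g\sigma$ is $\frac1{20}$-close to $\sigma$, and $d(gx_i,x_j)<1/(2N)$. So almost surely $\sigma_n$ is not rigid.
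\end{proof}

\begin{lemma}\label{many:lemma}
Let $P$ be a non-homogeneous piece of a cone with scaling factors $2^{k_n}$, and let $o\in P$. For every sufficiently large $m$ there are at least $2^{m/2}$ segments $\tau^i\subseteq P\cap B(o,1/2)$ which are limits of rigid rods of level $k_n-m$, and satisfy
$$d(g\tau^i(0),\tau^j(0))\geq 5\cdot 2^{-m}\qquad\text{for all } g\in\calG_P \text{ and } i\neq j.$$
\end{lemma}

\begin{proof}
Let $O\neq P$ be the closure of $\calG_P\cdot o$. The function $\varphi=d(\cdot,O)$ is $1$-Lipschitz and $\calG_P$-invariant. Take $b\in P\setminus O$ and a point $a\in O$ nearest to $b$. Sliding $b$ towards $a$ and applying an element of $\calG_P$, we may assume that $d(a,b)<1/4$ and $d(a,o)<1/4$. Let $\gamma\subseteq P$ be a geodesic from $a$ to $b$ which is a limit of geodesic edge paths $\gamma_n$. Then $\varphi(\gamma(t))=t$ for all $t$.

Each point of the middle third of $\gamma$ is avoided by a path from $a$ to $b$. By compactness, there is $s_0>0$ such that the closed ball of radius $s_0$ about any such point is avoided by a path from $a$ to $b$.

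For large $m$, the middle third of $\gamma_n$ almost surely contains $\lceil 2^{m/2}\rceil$ edge paths $\tau_n^i$ of length $2^{k_n-m}$ whose initial points are at least $5\cdot2^{k_n-m}$ apart. Let $\tau^i$ be their limits. The inequality in the statement follows from the invariance of $\varphi$. If also $2^{1-m}\leq s_0$, we may apply Lemma~\ref{detour:lemma} with $s=2^{1-m}$ at the midpoint of $\tau^i$ and lift the resulting path. This shows that $\tau^i_n$ is almost surely a rod.

Suppose that $\tau_n^i$ is almost surely not rigid. The witnesses define $g\in\calG$ such that $g\tau^i$ is $\frac1{10}$-close to $\tau^i$, and $g$ moves one mark to within $2^{-m}/(2N)$ of another. By \eqref{close:eq} we have $gP=P$, so $g$ preserves $\varphi$. This is impossible, since the values of $\varphi$ at distinct marks differ by at least $2^{-m}/N$.
\end{proof}

We now return from the cones to $X$. Fix $m_0\geq1$ such that
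\begin{equation}\label{m0:eq}
N\sum_{m\geq m_0}2^{-m/2}\leq\frac12 .
\end{equation}

\begin{lemma}\label{children:lemma}
There are $J$ and $k_0$ with the following property. For every rigid rod $\sigma$ of level $k\geq k_0$ there are an integer $m\in[m_0,J]$ and at least $2^{m/2}$ rigid rods of level $k-m$, called the \emph{children} of $\sigma$, such that:
\begin{enumerate}
\item each child lies in $B(\sigma(0),2^k)$ and is $J$-linked to $\sigma$;
\item if $\tau\neq\tau'$ are children, $g\in G$, and $g\sigma$ is $\frac15$-close to $\sigma$, then $d(g\tau(0),\tau'(0))>4\cdot2^{k-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, for each $n$ there is a rigid rod $\sigma_n$ of level $k_n\geq n$, starting at the identity, for which the conclusion fails with $J=n$. By Lemma~\ref{rod:lemma}, the limit $\sigma$ lies in a non-homogeneous piece $P$. Apply Lemma~\ref{many:lemma} with $o=\sigma(0)$ and some $m\geq m_0$.

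By Lemma~\ref{rod:lemma}(2), the rods $\tau^i_n$ almost surely satisfy (1) for some fixed $J$. They also satisfy (2) almost surely. Indeed, elements $g_n$ violating (2) would define an element of $\calG_P$ by \eqref{close:eq}, against the inequality in Lemma~\ref{many:lemma}. For $n\geq\max\{J,m\}$ this contradicts the choice of $\sigma_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hom:prop}]
Take $J$ and $k_0$ from Lemma~\ref{children:lemma}. Call a rod of level $k$ \emph{centred} if it starts within $2^{k+1}$ of the identity. There are finitely many centred rods of each level. Let $\calN_k$ be a maximal set of centred rods of level $k$ no two of which are $\frac1{10}$-close. For each centred rod $\sigma$ of level $k$, choose $[\sigma]\in\calN_k$ which is $\frac1{10}$-close to $\sigma$.

Draw an arrow $[\tau]\to[\sigma]$ whenever $\sigma$ is a centred rod of level $k\geq k_0$, and $\tau$ is a centred rod of level $k-m$ which is $J$-linked to $\sigma$, with $m_0\leq m\leq J$. We claim that, after increasing $k_0$,
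\begin{equation}\label{degree:eq}
\text{each element of $\calN_{k-m}$ has arrows to fewer than $N$ elements of $\calN_k$.}
\end{equation}
Suppose that this fails for a sequence of levels $k_n\to\infty$. We may assume that $m$ is constant. In the cone with scaling factors $2^{k_n}$, the source and the target of a sequence of arrows converge to segments in the same piece, by \eqref{close:eq} and Lemma~\ref{rod:lemma}(2). So we obtain $N$ segments of length $1$ in one piece and in one ball of radius $3$, no two of which are $\frac1{20}$-close. This contradicts the choice of $N$, and proves \eqref{degree:eq}.

Now assume that some piece is not homogeneous. By Lemma~\ref{many:lemma} there are rigid rods of arbitrarily large level. Take one, $\sigma_0$, of level $k>k_0$. Build a finite tree with root $\sigma_0$ by attaching to each rod of level at least $k_0$ a set of children.

A branch $\sigma_0,\sigma_1,\dots,\sigma_q$ from the root to a leaf has successive drops of level $m_1,\dots,m_q$, and $q\geq (k-k_0)/J$. Give it the weight $\prod_i2^{-m_i/2}$. Since a rod with drop $m$ has at least $2^{m/2}$ children, the total weight of the branches is at least $1$.

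Let $x=\sigma_q(0)\in G$. By Lemma~\ref{children:lemma}(1) and a geometric sum, all the rods $x^{-1}\sigma_i$ are centred. So the branch determines a path of arrows
$$[x^{-1}\sigma_q]\to[x^{-1}\sigma_{q-1}]\to\cdots\to[x^{-1}\sigma_0].$$

Distinct branches determine distinct paths. Indeed, suppose that two branches, whose leaves start at $x$ and $x'$, give the same path. Let $\sigma$ be the rod at which they split, and let $\tau\neq\tau'$ be the next rods, of level $l$. Then $[x^{-1}\sigma]=[x'^{-1}\sigma]$, so $g\sigma$ is $\frac15$-close to $\sigma$ for $g=x'x^{-1}$. Moreover,
$$d(g\tau(0),\tau'(0))\leq d(\tau(0),x)+d(x',\tau'(0))\leq4\cdot2^l .$$
This contradicts Lemma~\ref{children:lemma}(2).

Give weights to paths of arrows in the same way, according to the changes of level. By \eqref{degree:eq} and \eqref{m0:eq}, the paths with $q$ arrows and a given starting point have total weight at most $2^{-q}$. Our paths start in $\bigcup_{l<k_0}\calN_l$, a finite set whose cardinality $E$ does not depend on $k$. Therefore
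$$1\leq E\sum_{q\geq(k-k_0)/J}2^{-q},$$
which is false for large $k$.
\end{proof}

\section{Characterizing relatively hyperbolic spaces}\label{wide:sec}

We now prove Theorems~\ref{space:teo} and~\ref{wide:teo}. From the previous section we need only Lemma~\ref{piece:lemma}. Let $X$ be a geodesic space such that all pieces of its cones are $C$-wide, with $C\geq2$.

We first express, inside $X$, the property of lying near a common piece. For $x,y\in X$ and $t>0$, write $x\sim_t y$ if the following holds: for every $p$ with $d(p,\{x,y\})\geq t$, there is a path from $x$ to $y$ of length at most $C(d(x,y)+t)$ at distance at least $t/(3C)$ from $p$.

\begin{lemma}\label{sim:lemma}
Let $x=\lim x_n$ and $y=\lim y_n$ be points of a cone with scaling factors $d_n$, and let $t>0$.
\begin{enumerate}
\item If $x_n\sim_{td_n}y_n$ almost surely, then every point at distance more than $t$ from $\{x,y\}$ is avoided by a path from $x$ to $y$.
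\item If $x$ and $y$ are within $t/10$ of a piece $P$, then $x_n\sim_{td_n}y_n$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by passing to the limit.

For (2), suppose that the relation fails almost surely, as witnessed by points $p_n$. A geodesic $[x_n,y_n]$ must pass within $td_n/(3C)$ of $p_n$. So $p=\lim p_n$ exists, and $d(p,\{x,y\})\geq t$. Let $x',y',p'$ be the projections of $x,y,p$ to $P$.

If $d(p,P)\geq t/4$, let $c$ be a geodesic from $x'$ to $y'$. Otherwise $d(p',\{x',y'\})\geq t/2$, and we let $c$ be a path in $P$ from $x'$ to $y'$, of length at most $Cd(x',y')$ and at distance at least $t/(2C)$ from $p'$. Since $\pi_P$ is $1$-Lipschitz, in both cases the path $[x,x']\cup c\cup[y',y]$ is at distance at least $t/(2C)$ from $p$. Its length is at most $C(d(x,y)+2t/5)$. Lifting it contradicts the choice of $p_n$.
\end{proof}

Fix a $1$-dense subset $X_0\subseteq X$. For a Cayley graph we take the set of vertices.

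\begin{defn}
A \emph{frame of level $k$} is a pair $(x,y)$ of points of $X_0$ with $2^k\leq d(x,y)\leq2^{k+1}$ and $x\sim_{2^k/100}y$. Its \emph{base} is $x$. Two frames, of levels $k,k'$ with $|k-k'|\leq1$, are \emph{compatible} if $u\sim_tu'$ for every point $u$ of the first and every point $u'$ of the second, where $t=2^{\max\{k,k'\}}/10$.
\end{defn}

As before, it suffices to consider cones with scaling factors $2^{k_n}$. A sequence of frames is \emph{admissible} for such a cone if its levels are $k_n+j$ for some fixed $j\in\Z$, and its bases converge to a point of the cone. By Lemmas~\ref{sim:lemma}(1) and~\ref{piece:lemma}, exactly one piece passes within $2^j/100$ of both points of the limit pair. We call it the \emph{piece of the sequence}. Since pieces are geodesic and unbounded, Lemma~\ref{sim:lemma}(2) gives a converse:
\begin{equation}\label{exist:eq}
\parbox{0.85\textwidth}{for every piece $P$, every $x\in P$ and every $j\in\Z$, there is an admissible sequence of levels $k_n+j$ whose piece is $P$ and whose bases converge to $x$.}
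\end{equation}

\begin{lemma}\label{comp:lemma}
Two admissible sequences whose levels differ by at most one have the same piece if and only if they are almost surely compatible.
\end{lemma}

\begin{proof}
We may assume that the larger level is $k_n$. Let $(x,y)$ and $(x',y')$ be the limit pairs, and $P,P'$ the pieces. Both pairs have diameter at least $1/2$, and lie within $1/100$ of their pieces. If $P=P'$, compatibility follows from Lemma~\ref{sim:lemma}(2).

Conversely, assume compatibility. The point $\pi_P(x')$ is at distance more than $1/10$ from one of $x,y$, say from $x$. Then it differs from $\pi_P(x)$, so by \eqref{gate:eq} it lies on every path from $x$ to $x'$. By Lemma~\ref{sim:lemma}(1), it is within $1/10$ of $x'$. The same argument applies to $y'$. So $x'$ and $y'$ are within $1/10$ of $P$, and Lemma~\ref{piece:lemma}(1) gives $P=P'$.
\end{proof}

\begin{lemma}\label{frames:lemma}
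There is $k_0$ such that the following hold for all $k\geq k_0$.
\begin{enumerate}
\item Compatibility is an equivalence relation on the frames of levels $k$ and $k+1$ based in any given ball of radius $100\cdot2^k$.
\item Every frame of level $k$ is compatible with a frame of level $k+1$, and with a frame of level $k-1$, both based within $2^{k-1}$ of its own base.
\end{enumerate}
\end{lemma}

\begin{proof}
Counterexamples of levels $k_n\to\infty$ would form admissible sequences in a suitable cone. For (1), this contradicts Lemma~\ref{comp:lemma}. For (2), apply \eqref{exist:eq} with $j=\pm1$ at the point of the piece nearest to the limit of the bases, and use Lemma~\ref{comp:lemma} again.
\end{proof}

From now on all frames have level at least $k_0$. Two frames, the lower of which has level $k$, are \emph{neighbours} if they are compatible and their bases are at distance at most $10\cdot2^k$. Let $\approx$ be the equivalence relation generated by this one. The next lemma says that long chains of neighbours create no new local identifications.

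\begin{lemma}\label{local:lemma}
Let $f\approx g$ be frames of the same level $k$, whose bases are at distance at most $10\cdot2^k$. Then $f$ and $g$ are compatible.
\end{lemma}

\begin{proof}
For each frame $h$ of level $l$, use Lemma~\ref{frames:lemma}(2) repeatedly to choose frames $h=h^{(l)},h^{(l+1)},\dots$, where $h^{(m)}$ has level $m$ and is a neighbour of $h^{(m+1)}$. The base of $h^{(m)}$ is within $2^{m-1}$ of the base of $h$. By Lemma~\ref{frames:lemma}(1):
\begin{equation}\label{step:eq}
\parbox{0.85\textwidth}{if $h_1,h_2$ have level at most $m$ and bases at distance at most $10\cdot2^m$, then $h_1^{(m)},h_2^{(m)}$ are compatible if and only if $h_1^{(m+1)},h_2^{(m+1)}$ are.}
\end{equation}

Suppose that $h_1,h_2$ are neighbours. By Lemma~\ref{frames:lemma}(1), the frames $h_1^{(m)}$ and $h_2^{(m)}$ are compatible when $m$ is the larger of the two levels. By \eqref{step:eq}, they are compatible for all larger $m$ as well.

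Now join $f$ to $g$ by a finite chain of neighbours $h_i$. For large $m$, all the frames $h_i^{(m)}$ are based in one ball of radius $100\cdot2^m$. So $f^{(m)}$ and $g^{(m)}$ are compatible, by transitivity. Finally, use \eqref{step:eq} to descend from level $m$ to level $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{space:teo}]
We first note that two admissible sequences $(f_n),(g_n)$ have the same piece if and only if $f_n\approx g_n$ almost surely. To see this, replace them by $f_n^{(k_n+j)}$ and $g_n^{(k_n+j)}$, with $j$ so large that their bases are almost surely within $10\cdot2^{k_n+j}$ of each other. This changes neither the classes nor, by Lemma~\ref{comp:lemma}, the pieces. Then apply Lemmas~\ref{comp:lemma} and~\ref{local:lemma}.

For an equivalence class $\alpha$ of frames, let $A_\alpha^k$ be the set of bases of its frames of level $k$. Set $A_\alpha=A_\alpha^{k_0}$ and $\calA=\{A_\alpha\}$. By Lemma~\ref{frames:lemma}(2), the Hausdorff distance between $A_\alpha$ and $A_\alpha^k$ is at most $2^k$.

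Suppose that $A=\lim A_{\alpha_n}$ is non-empty in a cone with scaling factors $2^{k_n}$. Then there are admissible sequences $f_n\in\alpha_n$, and they all have the same piece $P$. For every $j\geq 0$, the set $\lim A_{\alpha_n}^{k_n-j}$ lies within $2^{-j}$ of $P$. It also contains $P$, by \eqref{exist:eq} and the first paragraph. So the Hausdorff distance between $A$ and $P$ is at most $2^{1-j}$. Both sets are closed, hence $A=P$.

By \eqref{exist:eq}, every piece arises in this way. By the first paragraph, two sequences of classes give the same piece only if they agree almost surely. Thus $X$ is asymptotically tree-graded with respect to $\calA$.
\end{proof}

The passage from subsets to subgroups rests on local finiteness, as in \cite{HK,Dru09}.

\begin{proof}[Proof of Theorem~\ref{wide:teo}]
Suppose that the pieces are $C$-wide, and carry out the construction above in a Cayley graph. The relation $\approx$ is $G$-invariant. There are finitely many $G$-orbits of frames of level $k_0$, and every class contains such a frame. So there are finitely many orbits of classes. Choose representatives $\alpha_1,\dots,\alpha_r$, with stabilizers $H_1,\dots,H_r$.

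An element of $G$ which carries one frame of $\alpha_i$ to another belongs to $H_i$. So $A_{\alpha_i}$ is a finite union of $H_i$-orbits. The classes $g\alpha_i$ correspond bijectively to the cosets $gH_i$, and the Hausdorff distance between $A_{g\alpha_i}$ and $gH_i$ is uniformly bounded. Hence $G$ is hyperbolic relative to $H_1,\dots,H_r$, and the non-empty limits of cosets are the pieces. Since $H_i$ is undistorted, its cones are bi-Lipschitz homeomorphic to pieces, so $H_i$ is wide.

Conversely, let $G$ be hyperbolic relative to wide subgroups $H_i$. The non-empty limits of cosets are uniformly bi-Lipschitz homeomorphic to cones of the $H_i$. They have no cut points, so they are the pieces.

By \cite[Proposition 1.1]{DMS}, a wide group has linear divergence. This means that, for some $C'$ and all $x,y,p$, there is a path from $x$ to $y$ of length at most $C'd(x,y)+C'$ which avoids the ball of radius $\frac12d(p,\{x,y\})-2$ about $p$. Passing to the limit, all pieces are $C$-wide for one constant $C$.
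\end{proof}

\section{The nilpotent case}\label{nil:sec}

In this section we complete the proof of Theorem~\ref{main:teo}. We quote two results.

The first is due to Montgomery and Zippin \cite{MZ}, and is used in this form in \cite{Gro81}. \emph{If a finite-dimensional proper geodesic space has a transitive isometry group, then that group is a Lie group.}

The second is due to Breuillard, Green and Tao \cite[Theorem 1.6]{BGT}. \emph{For every $M$ there is $c$ with the following property. Let $A$ be a finite symmetric subset of a group, containing the identity, such that $A^2$ is covered by $M$ left translates of $A$. Then there are subgroups $F\trianglelefteq\Gamma$ such that $F\subseteq A^4$, the quotient $\Gamma/F$ is nilpotent of class at most $c$, and $A$ is covered by $c$ left cosets of $\Gamma$.}

The next proof follows the relation between approximate groups and Lie groups found by Hrushovski \cite{Hru}.

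\begin{lemma}\label{nil:lemma}
Suppose that the pieces of the cones of $G$ are simply connected and $D$-doubling. Then each piece is a simply connected nilpotent Lie group of dimension at least $2$, with a left-invariant geodesic metric.
\end{lemma}

\begin{proof}
Let $P$ be a piece, and let $L$ be the closure of the image of $\calG_P$ in ${\rm Isom}(P)$. By Proposition~\ref{hom:prop} and the Arzel\`a--Ascoli theorem, $L$ is transitive. A doubling space is finite-dimensional, so $L$ is a Lie group.

Lie groups have no small subgroups. So there are a finite set $Z\subseteq P$ and $\varepsilon>0$, with ${\rm diam}\,Z>8\varepsilon$, such that
$$U=\{l\in L:\,d(lz,z)\leq4\varepsilon\text{ for all }z\in Z\}$$
contains no non-trivial subgroup. Represent each $z\in Z$ by a sequence $(z_n)$, and consider the finite symmetric sets
$$A_n=\{g\in G:\,d(gz_n,z_n)\leq\varepsilon d_n\text{ for all }z\in Z\}.$$
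By Lemma~\ref{piece:lemma}(1), every sequence $g_n\in A_n^4$ defines an element of $\calG_P$. Its image lies in $U$.

Let $E_n\subseteq A_n^2$ be a maximal subset such that $g^{-1}g'\notin A_n$ for distinct $g,g'\in E_n$. Then $A_n^2\subseteq E_nA_n$. Moreover $\lim|E_n|<\infty$, since otherwise a bounded subset of the proper space $P^Z$ would contain arbitrarily large $\varepsilon$-separated sets. So almost surely the theorem of Breuillard, Green and Tao gives subgroups $F_n\trianglelefteq\Gamma_n$, with a constant $c$ independent of $n$.

Let $\Lambda\leq L$ be the image of the group of those $(g_n)\in\calG_P$ with $g_n\in\Gamma_n$ almost surely. The sequences with $g_n\in F_n$ form a group whose image lies in $U$, and is therefore trivial. Hence $\Lambda$ is nilpotent of class at most $c$, and so is its closure $\overline\Lambda$.

The cosets covering $A_n$ can be taken to have representatives in $A_n$. So $c$ cosets of $\Lambda$ contain the images of all elements of $\calG_P$ which move each point of $Z$ by less than $\varepsilon$. By density, $c$ cosets of $\overline\Lambda$ cover a neighbourhood of the identity in $L$. Thus $\overline\Lambda$ has non-empty interior, and contains the identity component $L^0$.

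So $L^0$ is nilpotent. It is transitive, because $P$ is connected. Its point stabilizers are compact, and compact subgroups of a connected nilpotent Lie group are central. Hence the stabilizers act trivially on $P$, so they are trivial. Thus $P$ is identified with $L^0$. It is simply connected by hypothesis, and being a piece it is neither a point nor a line.
\end{proof}

\begin{lemma}\label{unif:lemma}
Under the same hypothesis, there is $C$ such that all pieces are $C$-wide.
\end{lemma}

\begin{proof}
By Lemma~\ref{nil:lemma}, a piece $P$ has a quotient group isomorphic to $\R^2$. The quotient metric is invariant and geodesic, so it comes from a norm \cite{Ber}. In particular $P$ is unbounded. In a normed plane, the circle of radius $t$ contains three points at mutual distance at least $t$. Lifting them, we see that the same holds for every sphere of radius $t$ in $P$.

We claim that there is $C_0$ with the following property. Any two points $x,y$ of a piece, at the same distance $t>0$ from a point $p$ of that piece, are joined by a path of length at most $C_0t$ at distance at least $t/C_0$ from $p$.

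If not, rescale a sequence of counterexamples so that $t=1$, and take an ultralimit $Y$. This is a complete, geodesic and doubling space, hence proper, and its isometry group is transitive. The limit of the points $p$ separates the limits of $x$ and $y$, since a path avoiding it could be lifted. So every $q\in Y$ separates two points at distance $1$ from $q$.

Suppose that $Y$ has a piece $Q$. For each $q\in Q$, one of these two points, say $z_q$, is separated by $q$ from $Q\setminus\{q\}$. Then $\pi_Q(z_q)=q$. By \eqref{gate:eq}, the points $z_q$ are at mutual distance at least $1$. Letting $q$ range over a segment contradicts properness.

So $Y$ is a real tree. Its unit spheres contain three points at mutual distance at least $1$, and these span a tripod with legs of length at least $1/2$. By transitivity, a segment of length $1/2$ branches off from every point of any geodesic. This again contradicts properness, and proves the claim.

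Finally, take any $x,y,p$ in a piece, with $0<t=d(p,x)\leq d(p,y)$. If $d(x,y)\leq t$, a geodesic from $x$ to $y$ stays at distance at least $t/2$ from $p$. Otherwise, move from $y$ along a geodesic towards $p$ until reaching distance $t$ from $p$, and then use the claim. The total length is at most $(1+C_0)d(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:teo}]
Suppose that the pieces are simply connected and $D$-doubling. By Lemma~\ref{unif:lemma} and Theorem~\ref{wide:teo}, $G$ is hyperbolic relative to wide subgroups $H_1,\dots,H_r$. Every cone of $H_i$ is bi-Lipschitz homeomorphic to a piece, hence proper. So $H_i$ is virtually nilpotent \cite{Gro81,Dru02}.

Conversely, let $G$ be hyperbolic relative to virtually nilpotent subgroups. By Pansu's theorem \cite{Pan}, the non-empty limits of their cosets are uniformly bi-Lipschitz homeomorphic to finitely many Carnot groups. Each of these is doubling and homeomorphic to a Euclidean space. The pieces are the limits of dimension at least $2$, so they are simply connected and uniformly doubling.
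\end{proof}

The subgroups $H_i$ found above are infinite and not virtually cyclic, so each contains $\Z^2$. This gives the last assertion of Corollary~\ref{quad:cor}.

\section{Some remarks on the hypotheses}

\begin{rem}
Simple connectivity cannot be dropped from Theorem~\ref{main:teo}. There are small cancellation groups which are not finitely presentable, and all of whose cones have only circles as pieces \cite{OOS}. Circles are uniformly doubling, but a group hyperbolic relative to virtually nilpotent subgroups is finitely presented \cite{Osi}.

Nor can the doubling condition be replaced by a bound on the topological dimension. Each cone of $F_2\times\Z$ is a single contractible piece of dimension two.
\end{rem}

\begin{rem}
Unlike Theorem~\ref{space:teo}, Proposition~\ref{hom:prop} has no analogue for general geodesic spaces. A Euclidean half-plane has simply connected and uniformly doubling pieces, and is itself a piece of one of its cones. The counting argument uses the transitive action to bring every leaf to the identity, and local finiteness to bound the number of starting points.
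\end{rem}

\begin{rem}
Two questions remain open. Can the uniform doubling condition in Theorem~\ref{main:teo} be weakened to local compactness of the pieces? Can simple connectivity be omitted when $G$ is finitely presented? Note also that our arguments proceed by compactness and give no explicit constants. In particular, they do not address the problem of the optimal constant raised in \cite{FS}.
\end{rem}

\end{document}
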